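\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lmm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\md}{\mathcal{D}}
\newcommand{\ml}{\mathcal{L}}
\newcommand{\mt}{\mathcal{T}}
\newcommand{\ve}{\varepsilon}
\newcommand{\sun}{\mathrm{SU}(N)}
\newcommand{\tr}{\operatorname{Tr}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\area}{\operatorname{area}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}
\title{Confinement in adjoint lattice QCD on a small circle}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Four-dimensional $\sun$ gauge theory with light quarks in the adjoint representation has been predicted to confine at weak coupling when one direction is a small circle along which the quarks are periodic. We prove this for the standard lattice theory, with the Wilson action and Wilson fermions, on $\Z^3\times(\Z/n\Z)$. Fix $N$, $n$, a positive number of flavors, and a small positive quark mass. We show that for all large $\beta$, the holonomy around the circle concentrates near the center symmetric value, and Wilson loops in the three infinite directions obey the area law with string tension at least $\exp(-\beta(\log\beta)^C)$. The action contains neither a scalar field nor a stabilizing term. Along the way, we show that the one-loop potential governs the holonomy in infinite volume. The massless case and the limit $n\to\infty$ remain open.
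\end{abstract}

\tableofcontents

\section{Lattice gauge theory with adjoint quarks}
Non-Abelian gauge theories in four dimensions are believed to confine at every coupling. On the lattice this is a classical theorem at strong coupling \cite{OS}, but the regime that matters for physics is weak coupling. There is one well-known setting in which physicists can derive confinement at weak coupling without changing the action: the quarks are in the adjoint representation, and one direction is a small circle \cite{KUY,U1,U2}. In this paper we prove that prediction for the lattice theory with massive quarks.

\subsection{Definition}
Fix integers $N\ge2$, $N_f\ge0$, $n\ge1$ and real numbers $m>0$, $\beta>0$. Let $K$ be a large power of two, and let
\[
\T:=(\Z/K\Z)^3,\qquad \Lambda:=\T\times(\Z/n\Z).
\]
We call the directions $1,2,3$ \emph{long}, and the fourth direction \emph{the circle}. An edge is a pair $(x,\mu)$, running from $x\in\Lambda$ to $x+e_\mu$. A configuration $U$ attaches a matrix $U_{x,\mu}\in\sun$ to each edge. For a plaquette $P=(x,\mu<\nu)$, put $U_P:=U_{x,\mu}U_{x+e_\mu,\nu}U_{x+e_\nu,\mu}^{-1}U_{x,\nu}^{-1}$. With $\|\cdot\|$ the Frobenius norm, the Wilson action is
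\[
S(U):=\sum_P\Re\tr(I-U_P)=\frac12\sum_P\|I-U_P\|^2 .
\]

Let $\gamma_1,\ldots,\gamma_4$ be anticommuting Hermitian $4\times4$ matrices with square $I$. On functions $\psi:\Lambda\to\C^4\otimes\mathfrak{sl}_N(\C)$, define $S_\mu\psi(x):=\pm\Ad(U_{x,\mu})\psi(x+e_\mu)$. The sign is negative exactly when $\mu\le3$ and $x_\mu=K-1$. So the quarks are antiperiodic in the long directions and \emph{periodic on the circle}. The Wilson--Dirac operator is
\[
\md:=4+m-\sum_{\mu=1}^4\Big(\frac{1-\gamma_\mu}2S_\mu+\frac{1+\gamma_\mu}2S_\mu^*\Big).
\]
Each summand is unitary. Hence $\md=(4+m)(I-T)$, where $T$ has operator norm at most $4/(4+m)$. The determinant of $I-tT$ is real by $\gamma_5$-Hermiticity and nonzero for $0\le t\le1$, so $\det\md>0$. \emph{Adjoint lattice QCD} with $N_f$ Dirac flavors is the probability measure
\begin{equation}\label{model}
Z^{-1}e^{-\beta S(U)}(\det\md)^{N_f}\prod_{x,\mu}dU_{x,\mu},
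\end{equation}
where $dU_{x,\mu}$ is normalized Haar measure. It is invariant under gauge transforms and translations. An \emph{infinite volume state} is any subsequential weak limit of \eqref{model} as $K\to\infty$.

\subsection{Wilson loops and the holonomy}
Let $\ell$ be a rectangular loop in a coordinate plane of $\Z^3\times\{0\}$, with perimeter $|\ell|$. The Wilson loop $W_\ell$ is $N^{-1}$ times the trace of the ordered product of the edge matrices along $\ell$. Since the circle is viewed as a space direction, these loops measure the potential between static sources in the fundamental representation. Confinement is the statement that $\E(W_\ell)$ decays exponentially in $\area(\ell)$.

For $x\in\Z^3$, the \emph{holonomy} $\Omega_x$ is the product of the $n$ edge matrices around the circle above $x$. Let
\[
\Omega_*:=\operatorname{diag}\big(e^{i\pi(N+1-2j)/N}\big)_{1\le j\le N}.
\]
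By Newton's identities, $\Omega\in\sun$ is conjugate to $\Omega_*$ if and only if $\tr\Omega^l=0$ for $1\le l<N$. This is the \emph{center symmetric} conjugacy class.

\section{The one-loop potential}
Every value of the holonomy is compatible with $S(U)=0$. The preferred value is therefore selected by fluctuations, through the following function. For $q\in[-\pi,\pi]^3$, let $M_0:=\sum_j(1-\cos q_j)$ and $M_m:=m+M_0$. Define the gluon and quark energies $E_G,E_F\ge0$ by
\[
\cosh E_G=1+M_0,\qquad \cosh E_F=1+\frac{\sum_j\sin^2q_j+M_m^2}{2(1+M_m)}.
\]
For $0\le r<1$ and $\Omega\in\sun$ with eigenvalues $z_1,\ldots,z_N$, let
\[
\Psi(r,\Omega):=\sum_{l\ge1}\frac{r^l}{l}|\tr\Omega^l|^2=-\sum_{j,k}\log|1-rz_j\bar z_k|.
\]
The \emph{one-loop potential} is $V:=N_fV_F+V_G$, where
\[
V_F(\Omega):=4\int\Psi(e^{-nE_F},\Omega)\frac{dq}{(2\pi)^3},\qquad V_G(\Omega):=-2\int\Psi(e^{-nE_G},\Omega)\frac{dq}{(2\pi)^3}.
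\]
This is the lattice form of the potential of \cite{GPY,Weiss,Hos,KUY}; see also \cite{Bring}. The next lemma is proved in Section \ref{potsec}.

\begin{lmm}\label{potlmm}
The function $V$ is continuous. There is $m_0=m_0(N,n)>0$ such that if $N_f\ge1$ and $0<m\le m_0$, then the minimizers of $V$ are exactly the conjugates of $\Omega_*$.
\end{lmm}

\section{Main results}
\subsection{The holonomy at weak coupling}
Our first result says that the one-loop potential makes the correct prediction in infinite volume.

\begin{thm}\label{holthm}
Fix $N\ge2$, $n\ge1$, $N_f\ge0$, $m>0$ and $\delta>0$. There are $c>0$ and $\beta_0$ such that for $\beta\ge\beta_0$, every infinite volume state satisfies
\[
\pp\big(V(\Omega_x)>\min V+\delta\big)\le e^{-c(\log\beta)^2}.
\]
In particular, if $N_f\ge1$ and $m\le m_0$, then $\E|\tr\Omega_x^l|\to0$ as $\beta\to\infty$, for $1\le l<N$.
\end{thm}

Without quarks the minimizers of $V$ are the central elements, and the theorem gives $|\tr\Omega_x|\to N$ in probability. Thus one light flavor reverses the behavior of the holonomy.

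\subsection{The area law}
The main result of the paper is the following.

\begin{thm}\label{areathm}
Fix $N\ge2$, $n\ge1$, $N_f\ge1$ and $0<m\le m_0(N,n)$. There are constants $C$ and $\beta_0$ such that for $\beta\ge\beta_0$, every infinite volume state and every rectangle $\ell$ satisfy
\[
|\E(W_\ell)|\le e^{-\sigma\area(\ell)},\qquad \sigma:=\exp\big(-\beta(\log\beta)^C\big).
\]
\end{thm}

The asymptotically free cases $N_f=1,2$ are included. The predicted string tension is exponentially small in $\beta$, so the exponent has the expected order up to the logarithmic factor. Note that $\beta_0$ depends on $n$ and $m$, and that no continuum limit is taken.

\subsection{Comparison with prior work}
The potential for the holonomy goes back to Gross, Pisarski and Yaffe \cite{GPY} and Weiss \cite{Weiss}. Hosotani \cite{Hos} observed that a holonomy can act as a Higgs field. Kovtun, \"Unsal and Yaffe \cite{KUY} argued that periodic adjoint quarks force the center symmetric value. \"Unsal \cite{U1,U2} then argued that the theory confines on a small circle, by a version of Polyakov's monopole mechanism \cite{Pol}. These arguments are perturbative or semiclassical. Simulations \cite{CD} support the picture. We know of no earlier proof of either prediction.

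On the rigorous side, Borgs and Seiler \cite{BS} proved deconfinement for the pure gauge theory on a circle at weak coupling. G\"opfert and Mack \cite{GM} proved the area law at all couplings for three-dimensional $\mathrm U(1)$ theory with the Villain action. Fr\"ohlich's comparison inequality \cite{Fr} transfers $\mathrm U(1)$ bounds to groups that contain all unimodular scalars; see also \cite{Ch26}.

The closest result is the recent theorem of Tomar \cite{Tomar}. It gives the area law in three dimensions for the Wilson action, for $\mathrm U(1)$ and for groups containing the scalars, and for the Georgi--Glashow model at infinite Higgs coupling. In all these cases, multiplication by a circle subgroup reduces the problem to a pure $\mathrm U(1)$ theory. In \eqref{model} there is no such reduction. The circle subgroup is selected dynamically, and both gluons and quarks are charged under it. A different weak coupling regime, with two compact directions and an 't~Hooft flux, is studied by Misumi \cite{Mis}.

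\subsection{Sketch of the proof}
We start from the method of Chatterjee \cite{Ch24}, who constructed a Gaussian scaling limit of $\mathrm{SU}(2)$ Yang--Mills--Higgs theory. It has three steps.
\begin{enumerate}
\item A lower bound on the partition function, combined with lattice symmetry, gives a small-field estimate that does not depend on the volume.
\item On boxes of intermediate size, the field is then nearly Gaussian.
\item Unitary gauge fixing turns the Higgs field into a mass term.
\end{enumerate}

Our model has no Higgs field, and we use the first two steps to produce one. On boxes of side about $(\log\beta)^2$, the field is close to a flat connection, and the Gaussian integral around that connection gives $V$. The chessboard estimate then proves Theorem \ref{holthm}. The use of chessboard estimates with a harmonic approximation follows \cite{BCN}, and the axial gauge computation is in the spirit of \cite{Ch16}.

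Next we take the third step, with the holonomy in place of the Higgs field. Once $\Omega_x$ is diagonalized, the off-diagonal gluons are massive. The diagonal ones are not, and we single out one angle $\theta_e$ per edge of $\T$. A finite range change of variables makes the massive fields nearly independent of $\theta$. We then condition on everything else, and on a noisy observation of the flux of $\theta$. What remains is a three-dimensional Villain model with phases and with sparse defects, and the defects depend on edge variables only through $N\theta_e$.

Section \ref{critsec} proves the area law for every such model. Reducing to a Villain model with a sparse frozen set, and ending with a Peierls estimate, is also the strategy of \cite{Tomar}. That paper adapts the expansions of \cite{GM}. We use instead the inequalities of \cite{MMP,RS}, which allow a direct comparison with a low temperature spin system.

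\subsection{Open questions}
The continuum theory on a fixed small circle corresponds to $n\to\infty$ with $\beta$ of order $\log n$, which is out of reach of this proof. So is the massless theory, where confinement is attributed to bound pairs of monopoles \cite{U2}. We also do not prove a mass gap, or that $\E(\tr\Omega_x)$ vanishes exactly in every Gibbs state at finite $\beta$.

\section{Proof of Lemma \ref{potlmm}}\label{potsec}
We have $0\le\Psi\le-N^2\log(1-r)$, and $E_G,E_F\ge c|q|$ uniformly for bounded $m\ge0$. By dominated convergence, $V$ is jointly continuous in $\Omega$ and $m\ge0$.

We use a theorem of Cohn and Kumar \cite[Theorem 1.2]{CK}: if $f$ is completely monotonic on $(0,4]$, then the regular $N$-gon minimizes $\sum_{j\ne k}f(|z_j-z_k|^2)$ among $N$ points of the unit circle. Since
\[
r\,\partial_r\Psi(r,\Omega)=\frac12\sum_{j,k}\Big(\frac{1-r^2}{(1-r)^2+r|z_j-z_k|^2}-1\Big),
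\]
the function $\tilde\Psi(r,\Omega):=\Psi(r,\Omega)-\Psi(r,\Omega_*)$ is nonnegative and nondecreasing in $r$. In particular, $\Omega_*$ minimizes $V_F$, so it suffices to treat $N_f=1$.

First take $m=0$. Since $\sum_j\sin^2q_j\le2M_0$, we have $E_F\le E_G$. Therefore
\begin{equation}\label{vlow}
V(\Omega)-V(\Omega_*)\ge2\int\tilde\Psi(e^{-nE_G},\Omega)\frac{dq}{(2\pi)^3}.
\end{equation}
The function $\tilde\Psi$ is analytic in $r\in(-1,1)$, and its first $N-1$ Taylor coefficients are $|\tr\Omega^l|^2/l$. So the right side is positive unless $\Omega$ is conjugate to $\Omega_*$.

Now move the eigenangles of $\Omega_*$ in a direction $y\ne0$ with $\sum_jy_j=0$. The second derivative of $\tilde\Psi(r,\cdot)$ in this direction is nonnegative and analytic in $r$. Its first $N-1$ Taylor coefficients are $2l|\sum_jy_jz_j^l|^2$, and they do not all vanish. By \eqref{vlow}, $V$ has a positive definite Hessian at $\Omega_*$.

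Near $\Omega_*$, the terms of $\Psi$ with $j\ne k$ are smooth in the eigenangles, uniformly in $r\le1$, and the other terms do not depend on $\Omega$. So as $m\to0$, the potential converges uniformly, and in $C^2$ near $\Omega_*$. Its gradient at $\Omega_*$ vanishes for every $m$, because each $\Psi(r,\cdot)$ is minimal there. The lemma follows.

\section{A criterion for confinement in three dimensions}\label{critsec}
In this section the lattice is $\T$, and constants depend only on $N$. Distances between edges, plaquettes and unit cubes are $\ell^\infty$ distances between their centers.

\subsection{Statement}
For angles $\theta_e\in\R/2\pi\Z$, let $d\theta_p$ be the oriented sum around the plaquette $p$. Let $\tau$ be the oriented indicator of the plaquettes that fill the rectangle $\ell$. The sum of $\theta$ around $\ell$ is then $\langle\tau,d\theta\rangle$.

A random set $D$ of cubes is \emph{$(R,\ve)$-sparse} if $\pp(A\subseteq D)\le\ve^{|A|}$ for every set $A$ whose elements are at mutual distance greater than $R$. By union bounds, the union of three such sets is $(R,3\ve^{1/3})$-sparse, and the $r$-neighborhood of one is $(R+2r,(2r+1)^3\ve)$-sparse.

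Let $R\ge2$ be an integer, $b\ge1$ and $\ve>0$. Consider a random triple $(\omega,\theta,\eta)$. The variable $\omega$ takes values in some measure space, and determines an angle $a_p$ and a real number $\lambda_p$ for each plaquette. The real numbers $\eta_p$ satisfy $\eta_p\equiv d\theta_p-a_p$ modulo $2\pi$. With respect to $d\omega$, Haar measure in $\theta$ and counting measure in $\eta$, the density is assumed to be
\begin{equation}\label{form}
\exp\Big(-\sum_p\big(\tfrac12b\eta_p^2+\lambda_p\eta_p\big)+\sum_\gamma\Phi_\gamma\Big)\prod_xG_x .
\end{equation}
Here $x$ runs over cubes. The index $\gamma$ runs over finite sequences of cubes with consecutive distances at most $R$, and $|\gamma|\ge1$ is the number of terms. We assume the following.
\begin{itemize}
\item[(A1)] $G_x\ge0$ is a function of $\omega$ and of the variables $N\theta_e$ and $\eta_p$ within distance $R$ of $x$. Also, $\Phi_\gamma$ is a function of $\omega$ and of the $N\theta_e$ within distance $R$ of $\gamma$, with $|\Phi_\gamma|\le\ve^{|\gamma|}$.
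\item[(A2)] The $\eta_p$ are independent centered Gaussians with variance $1/b$.
\item[(A3)] The variable $\omega$ determines a $(10R,\ve)$-sparse set of \emph{irregular} cubes. Every other cube is called \emph{regular} and satisfies
\[
|\log G_x|\le\Delta_x:=\ve\Big(1+b\sum_{p:\,d(p,x)\le R}\eta_p^2\Big).
\]
\item[(A4)] $W=W(\omega,\theta)$ satisfies $|W|\le1$. If $N\alpha_e=0$ for all $e$ within distance $R$ of $\ell$, then $W(\omega,\theta+\alpha)=e^{i\langle\tau,d\alpha\rangle}W(\omega,\theta)$.
\end{itemize}

\begin{prop}\label{crit}
There is a constant $C_0$, and for each $R$ and $b$ a power of two $s\le e^{C_0(b+R)}$, with the following property. Suppose that $\ve\le R^{-C_0}$ and that $\ell$ has corners in $s\Z^3$ and sides at least $100s$. If $K$ is large enough, depending on $\ell$, then (A1)--(A4) imply
\[
|\E(W)|\le\exp\big(C_0|\ell|-s^{-2}\area(\ell)\big).
\]
\end{prop}

The proof occupies the rest of this section.

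\subsection{Two inequalities for lattice Gaussians}
For a subset $A$ of a Euclidean space, let $\rho(A):=\sum_{x\in A}e^{-|x|^2/2}$. A lattice means a discrete subgroup. Part (a) below is the Gaussian case of an inequality of Messager, Miracle-Sol\'e and Pfister \cite{MMP}. Part (b) and the method of proof come from the work of Regev and Stephens-Davidowitz \cite{RS}.

\begin{lmm}\label{gauss}
Let $\ml$ be a lattice, and let $t$ and $y$ be vectors.
\begin{itemize}
\item[(a)] $\displaystyle\Big|\sum_{x\in\ml+t}e^{-|x|^2/2+i\langle y,x\rangle}\Big|\le\frac{\rho(\ml+t)}{\rho(\ml)}\sum_{x\in\ml}e^{-|x|^2/2+i\langle y,x\rangle}$.
\item[(b)] If $F$ is a linear contraction that maps $\ml$ into a lattice $\ml'$, then $\displaystyle\frac{\rho(\ml+t)}{\rho(\ml)}\le\frac{\rho(\ml'+Ft)}{\rho(\ml')}$.
\end{itemize}
\end{lmm}
\begin{proof}
The map $(x,x')\mapsto(u,v)=(x+x',x-x')$ is a bijection from $(\ml+t)\times\ml$ onto the pairs of points of $\ml+t$ that lie in a common coset $X$ of $2\ml$. It satisfies $|x|^2+|x'|^2=(|u|^2+|v|^2)/2$. Put $\varphi_X:=\sum_{u\in X}e^{-|u|^2/4+i\langle y,u\rangle/2}$. After multiplication by $\rho(\ml)$, the two sides of (a) become $|\sum_X\varphi_X^2|$ and $\sum_X|\varphi_X|^2$. This proves (a).

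For a linear functional $f$ we have $f(x)^2-f(x')^2=f(u)f(v)$. Therefore
\[
\sum_{x,x'}\big(f(x)^2-f(x')^2\big)e^{-(|x|^2+|x'|^2)/2}=\sum_X\Big(\sum_{u\in X}f(u)e^{-|u|^2/4}\Big)^2\ge0.
\]
This holds for every Euclidean norm. By differentiation, $\rho(\ml+t)/\rho(\ml)$ does not increase when a nonnegative quadratic form is added to $|x|^2$. The ratio is also at most $1$, by Poisson summation.

Apply these facts to the lattice $\ml\times\ml'$, the shift $(t,Ft)$ and the form
\[
|x|^2-\kappa|Fx|^2+\kappa|x'|^2+h|x'-Fx|^2,\qquad0<\kappa<1,\ h\ge0 .
\]
At $h=0$ the ratio factorizes, and is at most the ratio for $\ml'+Ft$ with the form $\kappa|x'|^2$. As $h\to\infty$ it tends to the left side of (b). Now let $\kappa\to1$.
\end{proof}

\subsection{Reduction to integer valued forms}
We use a Fortuin--Kasteleyn type coupling, as in \cite{ES}. Given $(\omega,\theta,\eta)$, make the following choices independently.
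\begin{itemize}
\item Mark every irregular cube.
\item Mark a regular cube $x$ with probability $1-e^{-\Delta_x}/G_x\le2\Delta_x$.
\item Select $\gamma$ with probability $1-\exp(-\Phi_\gamma-\ve^{|\gamma|})\le2\ve^{|\gamma|}$.
\end{itemize}
The joint density is proportional to
\begin{equation}\label{fk}
e^{-\sum_p(\frac12b_1\eta_p^2+\lambda_p\eta_p)}\prod_{x\text{ marked}}\big(G_xe^{\Delta_x}-1_{\{x\text{ regular}\}}\big)\prod_{\gamma\text{ selected}}\big(e^{\Phi_\gamma+\ve^{|\gamma|}}-1\big).
\end{equation}
The constant $b_1\in[b,2b]$ arises from collecting the factors $e^{-\Delta_x}$.

By (A2), the marked regular cubes form a $(10R,CR^3\ve)$-sparse set. If a set $A$ is covered by the selected sequences, then the product of $\ve^{-|\gamma|/2}$ over the selected $\gamma$ that meet $A$ is at least $\ve^{-|A|/2}$. By Markov's inequality, this has probability at most
\[
\ve^{|A|/2}\exp\Big(\sum_{\gamma\text{ meets }A}2\ve^{|\gamma|/2}\Big)\le(3\ve^{1/2})^{|A|}.
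\]
Let $D'$ consist of the cubes within distance $2R$ of a marked cube or a selected sequence. Then $D'$ is $(14R,\ve')$-sparse, with $\ve':=CR^4\ve^{1/6}$.

Fix a large box $\Lambda_0$ of cubes around $\ell$ that does not wrap around $\T$, and view it inside $\Z^3$. Let $D_0$ be the union of $D'\cap\Lambda_0$, the cubes within distance $2R$ of $\ell$, and all cubes outside $\Lambda_0$.

We now pass to the dual lattice. Cubes become vertices, plaquettes become \emph{bonds}, and edges become \emph{squares}. For a set $D$ of cubes, a $1$-form on the bonds of the complement $D^c$ is \emph{closed} if its circulation vanishes around every square of $D^c$. For $j=0,1$, let $\ml_j(D)$ be the set of closed integer valued forms on $D^c$ that are congruent modulo $N$ to $df+j\tau$ for some integer valued function $f$. If $D$ contains all cubes touching $\ell$, then $\tau$ is closed on $D^c$, and $\ml_1(D)=\ml_0(D)+\tau$. Let
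\[
\mathcal W:=\frac{\sum_{\nu\in\ml_1(D_0)}e^{-|\nu|^2/2b_1}}{\sum_{\nu\in\ml_0(D_0)}e^{-|\nu|^2/2b_1}}.
\]

\begin{lmm}\label{dual}
$|\E(W)|\le\E(\mathcal W)$.
\end{lmm}
\begin{proof}
Fix $\omega$, the marks and the selections. Let $\mathcal H$ be the compact group of edge configurations $\alpha$ such that $\alpha=0$ on the edges of cubes outside $\Lambda_0$, and $N\alpha=0$ on the edges and $d\alpha=0$ on the faces of cubes in $D_0$. Call a plaquette \emph{active} if it is a bond of $D_0^c$. For $\alpha\in\mathcal H$, $d\alpha$ vanishes on all other plaquettes.

By (A1), the two products in \eqref{fk} do not involve the active $\eta_p$, and they are invariant under $\theta\mapsto\theta+\alpha$. Sum over the active $\eta_p$ and use Poisson summation. Along a coset $\theta+\mathcal H$, the density becomes proportional to
\[
\prod_{p\text{ active}}\ \sum_{\nu\in\Z}e^{-\nu^2/2b_1+i\nu(d\alpha_p+y_p)}
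\]
for some real numbers $y_p$. By (A4), $W$ equals $e^{i\langle\tau,d\alpha\rangle}$ times a number of modulus at most $1$ along this coset.

Let $\mathcal M$ be the lattice of integer forms $\nu$ on active plaquettes such that $\langle\nu,d\alpha\rangle\equiv0$ modulo $2\pi$ for all $\alpha\in\mathcal H$. Integrate over $\alpha$ and apply Lemma \ref{gauss}(a). This bounds the modulus of the conditional expectation of $W$ by the ratio of the Gaussian masses of $\mathcal M+\tau$ and $\mathcal M$.

By Lemma \ref{gauss}(b), it remains to check that $\mathcal M\subseteq\ml_0(D_0)$. Take $\nu\in\mathcal M$. If $e$ is a square of $D_0^c$, every $\alpha$ supported on $e$ belongs to $\mathcal H$. So $\nu$ is closed. Next, a cycle in $D_0^c$ bounds an integer combination of squares of $\Lambda_0$, and $2\pi/N$ times this combination belongs to $\mathcal H$. So the circulation of $\nu$ around the cycle is divisible by $N$. Hence $\nu$ is a gradient modulo $N$.
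\end{proof}

\subsection{Repairing the defects}
We remove the defects one scale at a time, by the island construction of G\'acs in the form given in \cite{DRS}. Let $r_k:=60R\cdot100^k$. An \emph{island} of $D_k$ is a nonempty subset $X$ of diameter at most $r_k$ whose distance from $D_k\setminus X$ exceeds $4r_k$. Let $D_{k+1}$ be $D_k$ with all its islands removed.

\begin{lmm}\label{trees}
For each $x$ and $k$ there is a deterministic family $\mt_k(x)$ of at most $(CR^3)^{2^k}$ sets, such that $x\in D_k$ implies that one of them is contained in $D_0$. Each set consists of $2^k$ points within distance $r_k/10$ of $x$, at mutual distance greater than $14R$.
\end{lmm}
\begin{proof}
If $x\in D_{k+1}$, then the part of $D_k$ within distance $r_k/2$ of $x$ is not an island. So there is $y\in D_k$ with $r_k/2<d(x,y)\le5r_k$. Put $\mt_0(x):=\{\{x\}\}$. Let $\mt_{k+1}(x)$ consist of the unions of a member of $\mt_k(x)$ and a member of $\mt_k(y)$, with $y$ in this range of distances. The claims about distances follow by induction. The sizes $t_k$ of the families satisfy $t_{k+1}\le(11r_k)^3t_k^2$, which gives $t_k\le(1100r_0)^{3\cdot2^k}$.
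\end{proof}

\begin{lmm}\label{repair}
Suppose that the sides of $\ell$ exceed $r_{k-1}$. There is a linear map $\nu\mapsto\tilde\nu$ from real closed forms on $D_0^c$ to real closed forms on $D_k^c$, which sends $\ml_j(D_0)$ into $\ml_j(D_k)$ for $j=0,1$, and satisfies
\[
\sum_e\frac{\tilde\nu(e)^2}{\varrho(e)}\le|\nu|^2,\qquad\varrho(e):=2+\sum_{i<k}R^{C(i+1)^2}\#\{x\in D_i:d(x,e)\le2r_i\}.
\]
\end{lmm}
\begin{proof}
We pass from $D_i$ to $D_{i+1}$, for $i=0,\ldots,k-1$. No island meets the set of cubes touching $\ell$, or the complement of $\Lambda_0$, since these sets are connected and too large. For each island $X$ of $D_i$, let $Q_X$ be the box of radius $r_i+1$ around a point of $X$. These boxes are disjoint. Each meets $D_i$ only in $X$, which lies in its interior.

The surface of $Q_X$ is simply connected and avoids $D_i$. So the current form equals $du$ there, for a function $u$ that vanishes at a chosen corner. Extend $u$ by zero to the interior, and replace the form by $du$ on $Q_X$. A square with a vertex in the interior of $Q_X$ is contained in $Q_X$, so the new form is closed on $D_{i+1}^c$. Integrality is preserved.

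Suppose that the old form was congruent to $df+j\tau$. On $Q_X$ the form $\tau$ is closed, say $\tau=dv$. Then $u-jv-f$ is constant modulo $N$ on the surface. Redefining $f$ in the interior so that this remains true gives the congruence for the new form.

Each new value is at most $Cr_i$ times the largest old value on the surface. By induction, a bond $e$ that is last defined or changed at step $i$ satisfies
\[
|\tilde\nu(e)|\le\Big(\prod_{l\le i}Cr_l\Big)\max_{d(e',e)\le4r_i}|\nu(e')| .
\]
Such a bond lies within distance $2r_i$ of $D_i$. If the constant in $\varrho$ is large, these bonds contribute at most $2^{-i-2}|\nu|^2$ to the sum. The unchanged bonds contribute at most $|\nu|^2/2$.
\end{proof}

\subsection{Comparison with a spin system}
Let $A$, $J$ and $C_2$ be large constants, to be chosen below, and let $C_1\ge1$ be the absolute constant in \eqref{contract}. Put
\[
b':=2C_1Ab,\qquad M:=\lceil C_2e^{2\pi^2b'}\rceil .
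\]
Let $s$ be the least power of two that is at least $\max\{100M^2,Jb',100R\}$. Let $k$ be the least integer with $r_k\ge s$.

A \emph{block} is a box of $s^3$ unit cubes with corners in $s\Z^3$. The form $\tau$ vanishes inside blocks, and has a constant value $\tau_{BB'}$ on the bonds between adjacent blocks. Let $\Sigma$ be a box of blocks around $\ell$ whose boundary is at distance at least $10s\area(\ell)$ from $\ell$. Take $\Lambda_0$ to contain the $100s$-neighborhood of $\Sigma$.

In each block $B$, fix vertices $x_1,\ldots,x_{2M}$ at mutual distance at least $3M$. Let $\kappa_i$ and $\kappa_i'$ be the sums of $\varrho(e)(1+d(e,x_i))^{-4}$ over the bonds $e$ of $B$ with $d(e,x_i)\le M$ and with $d(e,x_i)>M$, respectively. Put
\[
\Xi_B:=\frac1M\sum_i\kappa_i+\sum_i\kappa_i'+\frac1{s^3}\sum_{e\text{ meets }B}\varrho(e).
\]
Since the dimension is three, $\Xi_B$ is a linear combination of the $\varrho(e)$ with total coefficient at most an absolute constant. Call $B$ \emph{good} if $B\cap D_k=\emptyset$ and $\Xi_B\le A$, and \emph{bad} otherwise.

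\begin{lmm}\label{badblocks}
If $C_0$ is large enough, depending on $A$, then any $l$ blocks of $\Sigma$ at distance at least $50s$ from $\ell$ are all bad with probability at most $(C/A)^{cl}$. Here $C$ and $c$ do not depend on $A$.
\end{lmm}
\begin{proof}
We have $1_{\{B\text{ bad}\}}\le\Xi_B/A+|B\cap D_k|$. Insert the definition of $\varrho$, and bound each $1_{\{x\in D_i\}}$ by the sum of $1_{\{X\subseteq D_0\}}$ over $X\in\mt_i(x)$. This gives
\[
1_{\{B\text{ bad}\}}\le\sum_Xc_B(X)1_{\{X\subseteq D'\}},
\]
with deterministic coefficients $c_B(X)\ge0$. The sets $X$, which may be empty, lie within distance $20s$ of $B$, where $D_0$ agrees with $D'$. Since $(i+1)^2\le3\cdot2^i$ and $s\le r_k$,
\[
\sum_Xc_B(X)(\ve')^{|X|}\le\frac CA\Big(2+\sum_{i\ge0}R^{C(i+1)^2}(CR^3\ve')^{2^i}\Big)+s^3(CR^3\ve')^{2^k}\le\frac{C'}A
\]
if $C_0$ is large. Among the $l$ blocks, choose at least $cl$ at mutual distance greater than $50s$. Multiply their bounds and use the sparseness of $D'$.
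\end{proof}

Give each block of $\Sigma$ a spin $\psi_B\in s^{-3}\Z/N\Z$. Define
\[
g(t):=\sum_{l\in\Z}e^{-(t+l)^2/2b'},\qquad\chi(t):=\sum_{l\in\Z}e^{-J(t+Nl)^2/2},
\]
\[
Z_j:=\sum_\psi\prod_Bg(\psi_B)^M\prod_{BB'}\chi(\psi_{B'}-\psi_B+j\tau_{BB'}).
\]
The last product is over the pairs of adjacent good blocks.

\begin{lmm}\label{spin}
$\mathcal W\le Z_1/Z_0$.
\end{lmm}
\begin{proof}
Let $\nu$ be a real closed form on $D_0^c$. On a good block, and on the union of two adjacent good blocks, $\tilde\nu=df$ for some function $f$. Let $f_B$ be the average of $f$ over $B$. In a good block, choose a set $I_B$ of $M$ indices with $\kappa_i\le A$. Define
\[
y_{B,i}:=f(x_i)-f_B\quad(i\in I_B),\qquad z_{BB'}:=f_{B'}-f_B .
\]
These are linear functions of $\nu$.

By the $\ell^1$ Poincar\'e inequality, the averages of $f$ over a dyadic box of side $r$ and over one of its eight children differ by at most $Cr^{-2}\sum|df(e)|$, summed over the larger box. Adding this over the dyadic boxes that contain $x_i$ gives the first of the bounds
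\[
|y_{B,i}|\le C\sum_{e\subseteq B}\frac{|\tilde\nu(e)|}{(1+d(e,x_i))^2},\qquad|z_{BB'}|\le\frac C{s^2}\sum_{e\subseteq B\cup B'}|\tilde\nu(e)| .
\]
The second is the Poincar\'e inequality on $B\cup B'$.

Split the first sum at distance $M$, and apply the Cauchy--Schwarz inequality with weights $\varrho(e)$ to all the sums. The balls of radius $M$ around the $x_i$ are disjoint, $\kappa_i\le A$ for $i\in I_B$, and $\sum_i\kappa_i'\le A$. By Lemma \ref{repair}, we get
\begin{equation}\label{contract}
\sum y_{B,i}^2+s\sum z_{BB'}^2\le C_1A|\nu|^2 .
\end{equation}
Consequently $\sum y_{B,i}^2/b'+J\sum z_{BB'}^2\le|\nu|^2/b_1$.

Let $\ml_j'$ be the set of vectors $(y,z)$ for which there are spins on the good blocks with
\[
y_{B,i}\in\Z-\psi_B,\qquad z_{BB'}\in\psi_{B'}-\psi_B+j\tau_{BB'}+N\Z .
\]
Then $\ml'_0$ is a lattice and $\ml'_1$ is a coset of it. If $\nu\in\ml_j(D_0)$, then $\tilde\nu\equiv df^0+j\tau$ modulo $N$ for some $f^0$. On each good block choose $f$ integer valued and congruent to $f^0$, and put $\psi_B:=f_B$. This shows that $(y,z)\in\ml'_j$.

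By Lemma \ref{gauss}(b), $\mathcal W$ is at most the ratio of the Gaussian masses of $\ml_1'$ and $\ml_0'$ for the form $\sum y^2/b'+J\sum z^2$. Each vector of $\ml'_j$ arises from exactly $N^l$ spin configurations, where $l$ is the number of connected components of good blocks. The spins of the bad blocks contribute the same factor to $Z_0$ and $Z_1$. So the ratio equals $Z_1/Z_0$.
\end{proof}

\subsection{Proof of Proposition \ref{crit}}
Let $\delta$ be a small constant, and let $\E_0$ denote expectation for the spin system with partition function $Z_0$. For large $J$ we have $e^{-JN^2/8}\le\chi\le2$. Moreover, $\chi(t+l)/\chi(t)\le Ce^{-J/4}$ if $t$ is within $1/4$ of $N\Z$ and $l\in\Z\setminus N\Z$.

By Poisson summation, $g(t)$ is proportional to $1+2\sum_{l\ge1}e^{-2\pi^2b'l^2}\cos2\pi lt$. Hence $g(t)/g(t')\le\exp(-\frac14e^{-2\pi^2b'})$ when $d(t,\Z)>1/8$ and $d(t',\Z)\le1/16$. So under $\E_0$, given all other spins, the event $d(\psi_B,\Z)>1/8$ has probability at most
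\[
p_0:=16\big(2e^{JN^2/8}\big)^6e^{-C_2/4}.
\]
Choose $J$, and then $C_2$, so that $Ce^{-J/4}+4e^{JN^2/8}p_0^{1/6}\le\delta$.

We now work on the lattice of blocks of $\Sigma$. Let $[\psi_B]\in\Z/N\Z$ be the nearest integer to $\psi_B$, with halves rounded up. Put $\Gamma:=d[\psi]+\tau$, a $1$-form with values in $\Z/N\Z$. Call two bonds of its support neighbors if they are within distance $2s$.

Every square around which $\tau$ has nonzero circulation contains a bond of the support. These squares form a chain along $\ell$, so all such bonds lie in one component. Let $\Gamma_0$ be the restriction of $\Gamma$ to this component. Then $\Gamma_0$ and $\tau$ have the same circulation around every square. Hence $\Gamma_0=\tau+dt$ for some function $t$ with values in $\Z/N\Z$.

The support of $\Gamma_0$ has at least $\area(\ell)/s^2$ bonds. This is clear if it reaches the boundary of $\Sigma$. Otherwise, take any of the $\area(\ell)/s^2$ lines of blocks that cross the rectangle perpendicularly, and close it up along the boundary of $\Sigma$. The circulation of $\Gamma_0$ around this cycle is $\pm1$, so the line contains a bond of the support. Also, since the support is connected and meets a fixed square, there are at most $C^l$ possible values of $\Gamma_0$ with $l$ bonds.

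Fix such a value, and substitute $\psi=\psi'+t$ in the corresponding part of $Z_1$. The factors $g$ are unchanged, $d\psi+\tau=d\psi'+\Gamma_0$, and $d[\psi']=0$ on the support of $\Gamma_0$. So this part of $Z_1$ is at most
\[
Z_0\,\E_0\prod_{BB'}\frac{\chi(\psi'_{B'}-\psi'_B+\Gamma_0(BB'))}{\chi(\psi'_{B'}-\psi'_B)}\,1_{\{[\psi'_B]=[\psi'_{B'}]\}},
\]
where the product is over the bonds of the support with two good endpoints. Each factor is at most $Ce^{-J/4}$, plus $2e^{JN^2/8}$ times the number of endpoints whose spin is farther than $1/8$ from $\Z$. A block is an endpoint of at most six bonds. Expanding the product, we find that the expectation is at most $\delta^{l'}$, where $l'$ is the number of factors.

Finally, average over the defects. At most $C|\ell|$ bonds are within distance $100s$ of $\ell$. For each other bond of the support, bound its contribution to $\delta^{l'}$ by $\delta+1_{\{B\text{ bad}\}}+1_{\{B'\text{ bad}\}}$. Expand the product and use Lemma \ref{badblocks} with $A$ large. This gives $\E(\delta^{l'})\le(3\delta)^{l-C|\ell|}$. By Lemmas \ref{dual} and \ref{spin},
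\[
|\E(W)|\le\sum_{l\ge\area(\ell)/s^2}C^l(3\delta)^{l-C|\ell|}.
\]
The constants $C$ here do not depend on $\delta$. Fixing $\delta$ small, and then $C_0$ large, completes the proof.

\section{Proofs of the main results}
In this section constants may depend on $N$, $N_f$, $n$, $m$ and $\delta$, but never on $\beta$ or $K$. We assume that $\beta$ is large, and $o(1)$ refers to $\beta\to\infty$, uniformly in $K$ and in the configuration. Let $L$ be the least power of two that is at least $(\log\beta)^2$, and assume that $K$ is much larger than $L$.

\subsection{Reflection positivity}
The next lemma is due to L\"uscher \cite{Lu}; see also \cite{MP}. We recall the argument for the form that we need.

\begin{lmm}\label{rp}
Let $\Theta$ be the reflection of a long direction in a pair of opposite planes of sites. The measure \eqref{model} is invariant under $\Theta$, and $\E(F\cdot\overline{F\circ\Theta})\ge0$ for every bounded function $F$ of the edges in one closed half of $\Lambda$.
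\end{lmm}
\begin{proof}
Say that $\Theta$ is $x_1\mapsto-x_1$, and take $\gamma_1=\operatorname{diag}(I,-I)$. The part of $\md$ acting within the slice $x_1=t$ has the form $\left(\begin{smallmatrix}B_t&C_t\\-C_t^*&B_t\end{smallmatrix}\right)$, where $B_t\ge1+m$ is Hermitian. Let $\mathcal U_t$ be the adjoint action of the edges from slice $t$ to slice $t+1$. Block elimination gives
\[
\det\md=\Big(\prod_t\det B_t\Big)\det\big(I+\mathcal U_{K-1}^*A_{K-1}\cdots\mathcal U_0^*A_0\big),\qquad
A_t:=\begin{pmatrix}B_t^{-1}&-B_t^{-1}C_t\\-C_t^*B_t^{-1}&B_t+C_t^*B_t^{-1}C_t\end{pmatrix}.
\]
Each $A_t$ is positive definite and depends only on slice $t$. Put $Y(U):=A_{K/2}^{1/2}\,\mathcal U_{K/2-1}^*A_{K/2-1}\cdots\mathcal U_0^*A_0^{1/2}$. The last determinant equals
\[
\det\big(I+Y(\Theta U)^*Y(U)\big)=\tr\big((\wedge Y(\Theta U))^*\wedge Y(U)\big),
\]
where $\wedge Y$ is the action of $Y$ on the exterior algebra. The other factors of the density split symmetrically between the two halves. So the density is a finite sum of terms $f\cdot\overline{f\circ\Theta}$, with $f$ a function of one closed half. Integrating first over the two open halves proves positivity. The density is real, so it is also invariant under $\Theta$.
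\end{proof}

For $r=1$ or $r=L$, an \emph{$r$-block} is the product of the circle with a closed cube of side $r$ with corners in $r\Z^3$. We use the chessboard estimate \cite{FILS}, \cite[Theorem 5.8]{Bis}, which follows from Lemma \ref{rp}. It says the following. Suppose that each $r$-block $B$ carries an event $\mathcal E_B$ depending only on its edges, and that the reflections map these events to one another. Then for any set $\mathcal A$ of $r$-blocks,
\begin{equation}\label{chess}
\pp\Big(\bigcap_{B\in\mathcal A}\mathcal E_B\Big)\le\pp\Big(\bigcap_{\text{all }B}\mathcal E_B\Big)^{|\mathcal A|(r/K)^3}.
\end{equation}

\subsection{Locality of determinants}\label{detsec}
Let $T$ be a matrix made of blocks $T(x,y)$ of bounded size, indexed by $x,y\in\T$. Suppose that $T(x,y)=0$ for $d(x,y)>1$, and that the operator norm of $T$ is at most $1-c$. The hopping matrix of $\md$ is an example. Then
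\[
\log|\det(I-T)|=\sum_xf_x,\qquad f_x:=-\Re\sum_{k\ge1}\frac1k\tr T^k(x,x),\qquad|f_x|\le C .
\]
The $k$th term depends only on the entries of $T$ within distance $k$ of $x$. It is Lipschitz in these entries with constant $C$, for the maximum norm, and it has size at most $Ce^{-ck}$.

Let $f_x^{\rm loc}$ be the sum of the terms with $k\le L$. For $k>L$, write $k=i+jL$ with $1\le i\le L$, and expand $\tr(T^i(T^L)^j)$ as a sum over sequences $\gamma$ of $j+1$ sites. This gives
\begin{equation}\label{loops}
\log|\det(I-T)|=\sum_xf_x^{\rm loc}+\sum_\gamma\Phi_\gamma,\qquad|\Phi_\gamma|\le e^{-cL|\gamma|}.
\end{equation}
Here $\gamma$ has steps of length at most $L$, and $\Phi_\gamma$ depends only on the entries within distance $L$ of $\gamma$.

\subsection{The key estimate}
Call a block \emph{smooth} if $\beta\Re\tr(I-U_P)\le L$ for all its plaquettes. The following is our version of the volume-independent estimate of \cite{Ch24}.

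\begin{lmm}\label{key}
For any set $\mathcal A$ of $L$-blocks, the probability that none of them is smooth is at most $e^{-cL|\mathcal A|}$.
\end{lmm}
\begin{proof}
The determinant lies between $e^{-CK^3}$ and $e^{CK^3}$. Restricting all edges to lie within $\beta^{-1/2}$ of $I$ gives $Z\ge\beta^{-CK^3}$. Hence $\E(e^{\beta S})\le\beta^{CK^3}$. If no $1$-block is smooth, then $\beta S\ge LK^3/4$. By Markov's inequality this has probability at most $e^{-LK^3/5}$. By \eqref{chess}, any $l$ given $1$-blocks all fail to be smooth with probability at most $e^{-Ll/5}$. Each $L$-block that is not smooth contains such a $1$-block, and there are $L^3$ choices for it.
\end{proof}

\subsection{Local free field approximation}
For a diagonal $\Omega\in\sun$, let $U^\Omega$ be the configuration that equals $\Omega$ on the circle edges from level $n-1$ to level $0$, and equals $I$ elsewhere.

\begin{lmm}\label{flat}
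On a smooth $L$-block, or on a smooth slice of it, some gauge transform of $U$ is within $L^3\beta^{-1/2}$ of $U^\Omega$ on every edge. Here $\Omega$ is a diagonalization of the holonomy at a corner.
\end{lmm}
\begin{proof}
Every plaquette matrix is within $\ve_0:=(2L/\beta)^{1/2}$ of $I$. Set to $I$ all circle edges except the last, and also a comb-shaped spanning tree at level $0$. Then diagonalize the holonomy at the corner by a constant gauge transform. Each long edge is now a product of at most $CL$ conjugates of plaquette matrices or their inverses, so it is within $CL\ve_0$ of $I$. Hence adjacent holonomies differ by at most $CL\ve_0$, and all of them are within $CL^2\ve_0$ of $\Omega$.
\end{proof}

We now compute the two determinants at $U^\Omega$. Let $e^{i\varphi_j}$ be the eigenvalues of $\Omega$. On the $(j,k)$ matrix entry, the momenta along the circle are $q_4=(2\pi l+\varphi_j-\varphi_k)/n$, and
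\begin{equation}\label{prod}
\prod_{l=1}^n(2\cosh E-2\cos q_4)=e^{nE}\big|1-e^{-nE+i(\varphi_j-\varphi_k)}\big|^2 .
\end{equation}
The symbol of $\md$ has spin determinant $(1+M_m)^2(2\cosh E_F-2\cos q_4)^2$. So for $U^\Omega$ on the infinite lattice, $f_x=c_F-V_F(\Omega)$, where $c_F$ does not depend on $\Omega$.

On a smooth $L$-block, apply Subsection \ref{detsec} and Lemma \ref{flat} at the sites farther than $\sqrt L$ from the boundary. This gives
\begin{equation}\label{quark}
\sum_xf_x=L^3\big(c_F-V_F(\Omega)+o(1)\big),
\end{equation}
where $x$ runs over the half-open cube of side $L$.

Next write $U=e^AU^\Omega$ on each edge. If $\|A\|\le CL^4\beta^{-1/2}$ on all edges of an $L$-block, then Taylor expansion shows that $\beta$ times the action of the block is $\frac\beta2\|d_\Omega A\|^2+o(1)$. Here $d_\Omega$ is the covariant curl at $U^\Omega$.

We will set $A=0$ on edges of direction $1$. Let $H$ be the matrix of the form $\|d_\Omega A\|^2$ on the remaining components in a box of side $L$, with $A=0$ on one face orthogonal to direction $1$. On the other faces we allow free or zero boundary conditions. The plaquettes containing direction $1$ show that $cL^{-2}\le H\le C$. The size of $H$ is $3n(N^2-1)L^3+O(L^2)$.

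\begin{lmm}\label{gluon}
Uniformly in $\Omega$, $\frac12\log\det H=L^3(c_G+V_G(\Omega)+o(1))$, where $c_G$ does not depend on $\Omega$ or on the boundary conditions.
\end{lmm}
\begin{proof}
Let $H'$ be the same operator with antiperiodic boundary condition in direction $1$ and periodic boundary conditions in directions $2$ and $3$. At momentum $q$, its eigenvalues are $2-2\cos q_1$ once and $2\cosh E_G-2\cos q_4$ twice. They lie in $[cL^{-2},C]$.

The matrices $H$ and $H'$ have a common principal submatrix that omits $O(L^2)$ indices of each. The corresponding Schur complements also have spectrum in $[cL^{-2},C]$. Hence $|\log\det H-\log\det H'|\le CL^2\log L$.

By \eqref{prod}, $L^{-3}\cdot\frac12\log\det H'$ is a Riemann sum for $c_G+V_G(\Omega)$. The part of the summand that depends on $\Omega$ is bounded by $C+C|\log|q||$, and is uniformly continuous away from $q=0$. Since $|q|\ge\pi/L$, the sums converge uniformly.
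\end{proof}

\subsection{Proof of Theorem \ref{holthm}}
Let $\mathcal E_B$ be the event that the $L$-block $B$ is smooth and contains a site $x$ with $V(\Omega_x)\ge\min V+\delta$.

\begin{lmm}\label{hol}
For any set $\mathcal A$ of $L$-blocks, $\pp(\bigcap_{B\in\mathcal A}\mathcal E_B)\le e^{-\delta L^3|\mathcal A|/2}$.
\end{lmm}
\begin{proof}
By \eqref{chess}, it suffices to treat the set of all blocks. We bound the integral of the weight in \eqref{model} over this event from above, and we bound $Z$ from below. Note that a factor $\beta^{O(L^2)}$ per block is $e^{o(L^3)}$.

\emph{Upper bound.} By \eqref{quark}, the determinant contributes a factor per block that depends, up to $e^{o(L^3)}$, only on the holonomy $\Omega$ at the lowest corner. By Lemma \ref{flat}, $V(\Omega)\ge\min V+\delta-o(1)$. Keep only the plaquettes and constraints inside the vertex-disjoint translates of $\{0,\ldots,L-1\}^3\times(\Z/n\Z)$. The integral then factorizes.

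In one such box, set all edges of direction $1$ to $I$ by gauge invariance, and fix the edges of the slice $x_1=0$. By Lemma \ref{flat}, a gauge transform independent of $x_1$ brings this slice within $L^3\beta^{-1/2}$ of $U^\Omega$. It preserves the Haar measure of the other slices. Smoothness then forces $U=e^AU^\Omega$ with $\|A\|\le CL^3\beta^{-1/2}$ on the whole box.

In the coordinates $A$, the total Haar density is a constant times $1+o(1)$. A Gaussian integral of a nonnegative quadratic form with prescribed boundary values is at most the integral with zero boundary values. So by Lemma \ref{gluon} and \eqref{quark}, each block contributes at most
\begin{equation}\label{perblock}
\exp\big(L^3(c(\beta)-V(\Omega)+o(1))\big).
\end{equation}
Here $c(\beta)$ collects the terms that do not depend on $\Omega$. Integration over the slice $x_1=0$ does not increase the bound.

\emph{Lower bound.} Let $\Omega$ be a diagonal minimizer of $V$. The edges $(x,1)$ with $x_1\not\equiv-1$ modulo $L$ form a forest, so we may set them to $I$. Restrict the other edges of direction $1$, and all remaining edges in the boundaries of blocks, to lie within $\beta^{-1}$ of $U^\Omega$. This costs $\beta^{-O(L^2)}$ per block. On all other edges, write $U=e^AU^\Omega$ and impose $\|A\|\le L^4\beta^{-1/2}$.

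Up to $o(1)$ per block, $\beta S$ is now a sum of separate forms $\frac\beta2\langle A,HA\rangle$, one for each block. Since $H\ge cL^{-2}$, Chebyshev's inequality shows that the restriction on $A$ retains at least half of each Gaussian integral. The estimate \eqref{quark} holds for these configurations by the same argument as before. So each block contributes at least \eqref{perblock}, with the same $c(\beta)$ and with $V(\Omega)=\min V$. Dividing the two bounds proves the lemma.
\end{proof}

Lemmas \ref{key} and \ref{hol}, applied to one block, give the first claim of Theorem \ref{holthm} in finite volume. The event in the theorem is open, so the bound passes to weak limits. The second claim follows from Lemma \ref{potlmm}.

\subsection{Probability density after gauge fixing}\label{gfsec}
From now on, $N_f\ge1$ and $m\le m_0$. Every conjugacy class of $\sun$ has a unique representative $\operatorname{diag}(e^{i\varphi_j})$ with $\varphi_1\ge\cdots\ge\varphi_N\ge\varphi_1-2\pi$ and $\sum\varphi_j=0$. Fix the gauge so that all circle edges equal $I$, except that the last one above each $x\in\T$ equals this representative of the holonomy. We denote it again by $\Omega_x$. The long edges are $U_{e,t}$, where $e$ is an edge of $\T$ and $t\in\Z/n\Z$. By invariance of Haar measure, the new variables have the density \eqref{model} with respect to Haar measure for the $U_{e,t}$ and the Weyl measure for the $\Omega_x$. Wilson loops are unchanged.

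Call $\Omega_x$ \emph{split} if $\|\Omega_x-\Omega_*\|\le1/(2N)$. By Lemma \ref{potlmm}, we can fix $\delta$ so that $V(\Omega_x)<\min V+\delta$ implies that $\Omega_x$ is split. Call an $L$-block \emph{tame} if it is smooth and all its holonomies are split. By Lemmas \ref{key} and \ref{hol},
\begin{equation}\label{tame}
\pp(\text{no block of }\mathcal A\text{ is tame})\le e^{-cL|\mathcal A|}.
\end{equation}

Let $\mathfrak m$ be the space of off-diagonal matrices in $\mathfrak{su}(N)$. We identify it with $\C^{N(N-1)/2}$ through the entries above the diagonal. Geodesic coordinates on the quotient of $\sun$ by its diagonal subgroup allow us to write almost every matrix uniquely as $e^wh$. Here $h$ is diagonal, and $w$ lies in a bounded open neighborhood $\mathcal O$ of $0$ in $\mathfrak m$. Haar measure becomes $\varpi(w)\,dw\,dh$, where $\varpi$ is smooth and positive on $\mathcal O$. We set $\varpi=0$ outside $\mathcal O$. The norm of $w$ is at most $C$ times the norm of the off-diagonal part of $e^wh$.

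Write $U_{e,t}=e^{w_{e,t}}h_{e,t}$. On circle edges, put $w=0$ and $h=U$. For an edge $e=(x,y)$ in a tame block, the $n$ plaquettes above $e$ give $\|\Omega_xU_{e,t}-U_{e,t}\Omega_y\|\le C(L/\beta)^{1/2}$. Both holonomies are split, so reading this entry by entry gives
\begin{equation}\label{wsmall}
\|w_{e,t}\|\le C(L/\beta)^{1/2}.
\end{equation}

Let $\zeta(\theta):=\operatorname{diag}(e^{-i(N-1)\theta},e^{i\theta},\ldots,e^{i\theta})$. Then $\Ad\zeta(\theta)$ depends only on $N\theta$, and $\zeta(\alpha)=e^{i\alpha}I$ when $N\alpha=0$. We enlarge the probability space by writing
\[
h_{e,t}=\hat h_{e,t}\,\zeta(\theta_e),
\]
with Haar reference measure for both $\hat h$ and $\theta$. This does not change the law of $U$. Let $\eta_p$ be independent centered Gaussians of variance $1/b$, independent of everything else, indexed by the plaquettes of $\T$. Put $a_p:=d\theta_p-\eta_p$ modulo $2\pi$. Our parameters are
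\[
R:=10L,\qquad\ve:=R^{-C_0},\qquad b:=\beta R^{C_0+1},
\]
where $C_0$ is the constant of Proposition \ref{crit}.

\emph{Expansion of the action.} Number the edges of a plaquette $P$ of $\Lambda$ so that $U_P=U_1U_2U_3^{-1}U_4^{-1}$. Put $v_1=w_1$, $v_2=h_1w_2h_1^{-1}$, $v_3=h_4w_3h_4^{-1}$ and $v_4=w_4$. Then
\[
U_P=e^{v_1}e^{v_2}h_Pe^{-v_3}e^{-v_4}.
\]
Let $v_P:=v_1+v_2-v_3-v_4$, $u_P:=\Re\tr(I-h_P)$ and $r_P:=\max_i\|w_i\|$. With $Y:=e^{-v_3}e^{-v_4}e^{v_1}e^{v_2}$, we have
\[
I-h_PY=(I-h_P)+(I-Y)-(I-h_P)(I-Y).
\]
Also $\tr((I-h_P)v_P)=0$, since $v_P$ is off-diagonal. Hence, for $r_P\le1$,
\begin{equation}\label{taylor}
\Re\tr(I-U_P)=u_P+\tfrac12\|v_P\|^2+O\big(\sqrt{u_P}\,r_P^2+r_P^3\big).
\end{equation}

If $P$ contains the circle direction, then $u_P$ does not depend on $\theta$. If $P$ lies above a plaquette $p$ of $\T$, then $h_P=\hat h_P\zeta(d\theta_p)$. In that case $u_P$ is a smooth function of $d\theta_p=a_p+\eta_p$, and $\sqrt{u_P}$ is Lipschitz. Let $u_P^0$ and $u_P'$ be its value and derivative at $a_p$. In the first case, put $u_P^0:=u_P$.

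\emph{The mass term.} Define a Hermitian matrix $Q$ by $\langle w,Qw\rangle=\frac12\sum_P\|v_P\|^2$, with one modification: wherever $\Omega_x$ is not split, we replace it by $\Omega_*$ in the definition of $v_P$. The plaquettes above an edge $e$ starting at $x$ contribute half of
\[
\sum_{t<n-1}\|w_{e,t}-w_{e,t+1}\|^2+\|w_{e,n-1}-\Omega_xw_{e,0}\Omega_x^{-1}\|^2 .
\]
This is at least $c\sum_t\|w_{e,t}\|^2$, because $\Ad\Omega_x-I$ has a bounded inverse on $\mathfrak m$. So $c\le Q\le C$ for all values of the variables. Grouping edges by their starting points, we can write $Q=\kappa(I-T_Q)$, where $\kappa$ is a constant, $T_Q\ge0$, and $T_Q$ is of the type considered in Subsection \ref{detsec}. It depends on $\theta$ only through $N\theta$.

\emph{Change of variables.} Let
\[
F:=\kappa^{-1/2}\sum_{k=0}^L\binom{2k}k4^{-k}T_Q^k,\qquad X:=I-FQF .
\]
The sum is a truncation of the series for $Q^{-1/2}$. Hence $c\le F\le C$ and $0\le X\le e^{-cL}$. The matrices $F$ and $X$ have ranges $L$ and $2L+1$. Substitute
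\[
w=\beta^{-1/2}F\xi .
\]
Then $\beta\langle w,Qw\rangle=|\xi|^2-\langle\xi,X\xi\rangle$. The real Jacobian is a constant times $(\det F)^2=\det(I-X)/\det Q$.

\subsection{Proof of Theorem \ref{areathm}}
We apply Proposition \ref{crit} with $\omega:=(\Omega,\hat h,\xi,a)$. We identify each unit cube of $\T$ with its lowest corner, and assign edges and plaquettes to their base points. Condition (A2) holds by construction.

\emph{Condition (A1).} Expand $\det\md$ and $\det Q$ by \eqref{loops}. Expand $\log\det(I-X)=-\sum_k\tr X^k/k$ as a sum over sequences of $k$ sites. Collecting all terms indexed by sequences gives functions $\Phi_\gamma$ with $|\Phi_\gamma|\le e^{-cL|\gamma|}\le\ve^{|\gamma|}$. They depend only on $\omega$ and on $N\theta$ within distance $R$ of $\gamma$. The reason is that $\md$ involves $U$ only through $\Ad U$, and $w$ is a finite range function of $\omega$ and $N\theta$.

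Let $f_x^{\rm loc}(U)$ be the local term for $\md$, and let $f_x^{\rm loc}(Q)$ be the local term for $Q$. Consider
\[
N_ff_x^{\rm loc}(h)-f_x^{\rm loc}(Q),
\]
where the first term is evaluated at the diagonal configuration $h$. For fixed $\omega$, this is invariant under gauge transforms of $\theta$, since these conjugate both matrices by block diagonal unitaries. In a comb gauge on the box of radius $L+2$ around $x$, each $\theta_e$ is a signed sum of at most $CL$ plaquette variables. Substituting these sums, we can write the expression as $\Gamma_x(d\theta)$. The function $\Gamma_x$ is defined for arbitrary plaquette angles, and its Lipschitz constant for the maximum norm is at most $CL^2$.

Let $\lambda_p$ be the sum of $\beta u_P'$ over the plaquettes $P$ above $p$. Absorb into $d\omega$ the factor
\[
\exp\Big(-|\xi|^2-\beta\sum_Pu_P^0+\sum_x\Gamma_x(a)\Big).
\]
The density then has the form \eqref{form}, where $\log G_x$ is the sum of the following terms over the edges and plaquettes assigned to $x$:
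\begin{itemize}
\item[(i)] $-\beta(u_P-u_P^0-u_P'\eta_p)$, for $P$ above a plaquette $p$;
\item[(ii)] $-\beta\big(\Re\tr(I-U_P)-u_P-\frac12\|v_P\|^2\big)$, with $v_P$ as in the definition of $Q$;
\item[(iii)] $\log(\varpi(w_{e,t})/\varpi(0))$, which may be $-\infty$;
\item[(iv)] $\Re\langle\xi_x,(X\xi)_x\rangle$;
\item[(v)] $N_f(f_x^{\rm loc}(U)-f_x^{\rm loc}(h))$;
\item[(vi)] $\Gamma_x(a+\eta)-\Gamma_x(a)$.
\end{itemize}
Each term is a function of $\omega$ and of $N\theta$ and $\eta$ within distance $R$ of $x$. For (ii), use $\tr U_P=\tr(h_PY)$. This proves (A1).

\emph{Condition (A3).} Call $x$ regular if, within distance $R$ of $x$, all holonomies are split, $|\xi_y|\le L^5$ for all sites $y$, and $\beta u_P^0\le L^2$ for all plaquettes $P$. This depends only on $\omega$.

If $x$ is regular, then $\|w\|\le L^9\beta^{-1/2}$ within distance $R/2$ of $x$. Let $\bar\eta$ be the maximum of $|\eta_p|$ within distance $R$ of $x$. The term (i) is at most $C\beta\bar\eta^2$ in absolute value. By \eqref{taylor}, the term (ii) is at most $CL^{18}\bar\eta+CL^{27}\beta^{-1/2}$. The terms (iii) and (v) are at most $CL^{10}\beta^{-1/2}$. The term (iv) is at most $CL^{13}e^{-cL}$, and (vi) is at most $CL^2\bar\eta$. Since $L\le2(\log\beta)^2$, we get
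\[
|\log G_x|\le\frac\ve2+CL^{18}\bar\eta+C\beta\bar\eta^2\le\ve+C'\beta\bar\eta^2\le\ve(1+b\bar\eta^2).
\]

It remains to show that the irregular cubes are sparse. Suppose that all $L$-blocks within distance $2R$ of $x$ are tame, and that $|\eta_p|\le\beta^{-1/2}$ within this distance. We claim that $x$ is regular. Indeed,
\[
\xi=\beta^{1/2}(I-X)^{-1}FQw .
\]
As an operator on $\ell^\infty$, $(I-X)^{-1}-I$ has norm at most $CL^3e^{-cL}$. The matrix $FQ$ has range $L+1$ and bounded entries, and $w$ is bounded everywhere. So \eqref{wsmall} gives, for $y$ within distance $R$ of $x$,
\[
|\xi_y|\le CL^{7/2}+C\beta^{1/2}L^6e^{-cL}\le L^5 .
\]
Moreover, $\sqrt{u_P^0}\le\|I-U_P\|+Cr_P+C\beta^{-1/2}\le C(L/\beta)^{1/2}$. This proves the claim.

Thus every irregular cube has a witness within distance $2R$: either a block that is not tame, or a plaquette with $|\eta_p|>\beta^{-1/2}$. The latter event has probability at most $2e^{-R/2}$. Cubes at mutual distance greater than $10R$ have distinct witnesses. By \eqref{tame} and the independence of $\eta$ from $U$, the irregular set is $(10R,CR^3e^{-cL})$-sparse. For large $\beta$ this gives (A3).

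\emph{Condition (A4).} Suppose that $N\alpha_e=0$ within distance $R$ of $\ell$. Replacing $\theta$ by $\theta+\alpha$ at fixed $\omega$ leaves $w$ unchanged on the edges of $\ell$. It multiplies each $U_{e,0}$ on $\ell$ by the scalar $e^{i\alpha_e}$. So $W_\ell$ satisfies (A4).

\emph{Conclusion.} Proposition \ref{crit} and translation invariance now show that in every infinite volume state,
\begin{equation}\label{almost}
|\E(W_\ell)|\le\exp\big(C_0|\ell|-s^{-2}\area(\ell)\big)
\end{equation}
whenever the sides of $\ell$ are large multiples of $s$. Here $s$ is a power of two and $s\le e^{C_0(b+R)}$. Hence $s^{-2}\ge\exp(-\beta(\log\beta)^C)$.

We remove the perimeter term by the reflection argument of \cite{Sei}. Let $\ell$ be any rectangle, and let $\ell'$ be the rectangle obtained by doubling it across one of its sides. Let $F_1$ be the product of the edge matrices along the other three sides. Let $F_2$ be the product along the chosen side, with the same starting point. Apply the Cauchy--Schwarz inequality for the form of Lemma \ref{rp} to the entries of $F_1$ and $F_2$, and sum over the entries. This gives
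\[
|\E(W_\ell)|^2\le\E(W_{\ell'}).
\]
Doubling each side $k$ times and using \eqref{almost}, we get for all large $k$ that
\[
|\E(W_\ell)|\le\exp\big(2^{-k}C_0|\ell|-s^{-2}\area(\ell)\big).
\]
Letting $k\to\infty$ completes the proof of Theorem \ref{areathm}.

\end{document}
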